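# Arithmetic monodromy of cyclic covers of $\mathbb P^n$ branched along hyperplanes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gerkmann, Sheng and Zuo proved that the Calabi–Yau threefolds coming from eight planes in $\mathbb P^3$ have Zariski dense monodromy in $\mathrm{Sp}_{20}$. We prove that this monodromy group has finite index in $\mathrm{Sp}_{20}(\mathbb Z)$, and we identify it as an explicit congruence subgroup. More generally, we prove Xu's conjecture that double covers of $\mathbb P^n$ branched along hyperplanes in general position have arithmetic monodromy. This follows from an arithmeticity theorem for cyclic covers of arbitrary degree.

## 1. Introduction

Fix $n\ge1$, $m\ge n+3$, and roots of unity $t_1,\dots,t_m\neq1$ with product $1$. Write $t_i=\exp(2\pi\sqrt{-1}\,\alpha_i)$ with $\sum\alpha_i=0$, and put $K=\mathbb Q(t_1,\dots,t_m)$ and $\varepsilon=(-1)^n$. For $S\subset[m]=\{1,\dots,m\}$ put
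$$t_S=\prod_{i\in S}t_i,\qquad \pi_S=\prod_{i\in S}(1-t_i).$$

Let $M$ be the space of $m$-tuples of linear forms $\ell_i$ on $\mathbb C^{n+1}$, any $n+1$ of which are independent. Let $U\subset\mathbb P^n$ be the complement of the corresponding hyperplanes. The branches of $\prod\ell_i^{\alpha_i}$ span a rank one $K$-local system $\mathcal L$ on $U$. Put $V=H_n(U,\mathcal L)$.

Since all $t_i\ne1$, the space $V$ is also the Borel–Moore homology, and it carries a nondegenerate $\varepsilon$-Hermitian intersection form. The **monodromy group** $\Gamma$ is the image of $\pi_1(M)$ in $\mathrm{GL}(V)$. It preserves the form and an $\mathcal O_K$-lattice. We call $\Gamma$ **arithmetic** if it has finite index in the full isometry group of that lattice.

For $r\mid m$, the nontrivial eigenspaces in the middle cohomology of the cover $y^r=\prod\ell_i$ are the spaces $V$ with $t_1=\dots=t_m$ an $r$-th root of unity. For $r=2$ and $(n,m)=(3,8)$, the space $V$ is $H^3$ of the Calabi–Yau threefold of [GSZ]. Loops of coordinate changes and of rescalings of the $\ell_i$ act by roots of unity. So working over the moduli space of arrangements instead of $M$ changes $\Gamma$ only by a finite group of scalars.

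### Previous results

* Non-modularity and Zariski density for eight planes were proved in [GSZ] and [GSSZ].
* Sheng, Xu and Zuo [SXZ] extended this to Calabi–Yau covers of higher dimension.
* Xu [X] proved Zariski density for all double covers and for most eigenspaces of $y^r=\prod\ell_i$. He conjectured that the monodromy of double covers is arithmetic for all even $m\ge n+3$ [X, Question 1.1 and the sentence after it].
* Xia and Xu [XX] determined the $p$-adic monodromy of double covers for all odd primes $p$.
* Arithmeticity was known for hyperelliptic curves [A], for double planes branched along six lines [MSY], and for many cyclic covers of $\mathbb P^1$ [V2, MN].

Neither Zariski density nor large $p$-adic monodromy implies arithmeticity.

### New results

**Theorem A.** *Let $2\le n\le m-4$. Suppose that $t_J=1$ for some nonempty proper subset $J\subset[m]$. If $(n,m,|J|)=(2,6,3)$, suppose also that all $t_i$ are equal. Then $\Gamma$ is arithmetic.*

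If all $t_i^r=1$ and $m>r$, such a $J$ exists by the pigeonhole principle. The theorem fails for $n=1$: the Deligne–Mostow weights $\frac1{12}(3,3,3,3,5,7)$ have $t_5t_6=1$ and give a non-arithmetic lattice [DM]. By Theorem A, the same weights give an arithmetic group for $n=2$.

**Corollary B.**

1. *Xu's conjecture holds: the monodromy of double covers is arithmetic for all $n\ge1$ and all even $m\ge n+3$.*
2. *If $r\mid m$, $m\ge2r$ and $2\le n\le m-4$, then the monodromy on every nontrivial eigenspace of $y^r=\prod\ell_i$ is arithmetic.*

For double covers we determine the group. Put
$$H_{\mathbb Z}=\Big\{\sum x_ie_i\in\mathbb Z^m:\sum x_i=0\Big\}\Big/\,\mathbb Z(e_1-e_2+\dots-e_m),\qquad \gamma_{ij}=e_j-e_i.$$
This lattice has a unimodular alternating form in which $(\gamma_{i-1,i},\gamma_{i,i+1})=1$ and non-consecutive $\gamma_{i,i+1}$ are orthogonal. Give $L=\bigwedge^nH_{\mathbb Z}$ the induced unimodular form.

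Let $\mathcal I$ be the set of $(n+1)$-subsets of $[m]$. For $I=\{i_0<\dots<i_n\}$ put $\delta_I=\gamma_{i_0i_1}\wedge\dots\wedge\gamma_{i_{n-1}i_n}$. For sets of equal size put $d(S,S')=|S\setminus S'|$. Let $C$ be the matrix $C_{II'}=(\delta_{I'},\delta_I)$, and define
$$\mathcal G=\big\{a=(a_{II'}):\ a_{II'}\in2^{1+d(I,I')}\mathbb Z_2,\ \ a+\varepsilon a^{t}+\varepsilon a^{t}Ca=0\big\},$$
$$g_a(x)=x+\sum_{I,I'}a_{II'}\,(x,\delta_{I'})\,\delta_I\qquad(x\in L\otimes\mathbb Z_2).$$

For odd $n$ let $\mathfrak A=\mathrm{Sp}(L)$. For even $n$ let $\mathfrak A\subset\mathrm O(L)$ be the kernel of the rational spinor norm, normalized so that the reflection in $x$ has norm $(x,x)$. Let $\mathfrak A(N)$ be the principal congruence subgroup of level $N$.

**Theorem C.** *Let all $t_i=-1$ and $2\le n\le m-4$. Then $V=L\otimes\mathbb Q$, and:*

1. *$\Gamma=\{g\in\mathfrak A:\ g=g_a\text{ for some }a\in\mathcal G\}$.*
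2. *$\mathfrak A(2^{D+1})\subset\Gamma\subset\mathfrak A(2)$, where $D=\min(n,m-n-2)$.*
3. *If $n\ge3$ and $m\ge2n+2$, then $\Gamma\not\supset\mathfrak A(2^{n-2})$.*

*In particular, the monodromy group of the eight-plane family lies between the principal congruence subgroups of levels $16$ and $2$ in $\mathrm{Sp}_{20}(\mathbb Z)$. Its index in the latter is at least $2^{140}$.*

This implies the Zariski density theorem of [GSZ], and hence their non-modularity theorem. We make no claim when no proper subproduct $t_J$ equals $1$, nor in the case excluded from Theorem A.

### Tools

We use two results on arithmetic groups.

**(U)** (Tits, Vaserstein, Raghunathan [R2], Venkataramana [V1]; see [V2, §2] for this form.) Let $G$ be an absolutely almost simple group of rank at least $2$ over a number field $k$. Let $N^\pm$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups. A subgroup of $G(\mathcal O_k)$ containing finite index subgroups of both $N^\pm(\mathcal O_k)$ has finite index.

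**(CSP)** ([BMS], [R1], [PR].) Let $G$ be the symplectic or spin group of a nondegenerate rational form of dimension at least $6$ and Witt index at least $2$. Then every finite index subgroup of $G(\mathbb Z)$ is a congruence subgroup.

Applying (U) to monodromy groups follows [V2]. Describing the monodromy by reflections, with base point on the locus $\mathbb P^n=\mathrm{Sym}^n\mathbb P^1$, goes back to [MSTY]; see also [X, §3]. The main new step is to find an isotropic vector whose orthogonal hyperplane is spanned by a connected set of vanishing cycles, together with one suitable unipotent element fixing it.

## 2. Vanishing cycles

Choose real points $p_1<\dots<p_m$ and let $\Sigma=\mathbb P^1\setminus\{p_i\}$. Let $H$ be the space $V$ for $n=1$. Let $\gamma_{ij}\in H$ be an arc from $p_i$ to $p_j$ in the upper half plane, loaded with a fixed branch there.

The following description is standard [DM, KY]. We have
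$$H=\Big\{\sum x_ie_i\in K^m:\sum x_i=0\Big\}\Big/Kw,\qquad w=\sum w_ie_i,\quad w_i=(1-t_i)t_1\cdots t_{i-1},$$
with $\gamma_{ij}=e_j-e_i$. The intersection form $\langle\,,\rangle$, taken linear in the first variable, is induced up to a constant by
$$B(e_i,e_i)=\frac1{1-t_i},\qquad B(e_i,e_j)=1\ \ (i<j),\qquad B(e_i,e_j)=0\ \ (i>j).$$

For a nonempty proper subset $S=\{s_0<\dots<s_k\}$, let $H_S$ be the span of the $\gamma_{ij}$ with $i,j\in S$. It has dimension $k$. Put $\delta_S=\gamma_{s_0s_1}\wedge\dots\wedge\gamma_{s_{k-1}s_k}$, with $\delta_S=1$ if $k=0$. The formula for $B$ gives:

**(2.1)** If $S$ is an interval of $[m]$, then each $e_j$ with $j\notin S$ is $B$-orthogonal, on both sides, to the sum-zero vectors supported on $S$. In particular $H_S\perp H_{S^c}$.

Identify $\mathbb P^n=\mathrm{Sym}^n\mathbb P^1$ with the projective space of polynomials $f=\sum_{k\le n}c_kX^k$, and take $\ell_i(f)=f(p_i)$ as base point. Then $U=\mathrm{Sym}^n\Sigma$. The twisted homology of $\Sigma$ is concentrated in degree one. So the Künneth formula and passage to $S_n$-coinvariants give
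$$V=\textstyle\bigwedge^nH.$$
This identification is compatible with moving the $p_i$. We scale the form on $V$ to be the $n$-th exterior power of the form on $H$.

The $\delta_I$ with $I\in\mathcal I$, $1\in I$, $m\notin I$ form a basis of $V$. We have the relations
$$\sum_{i\in T}\pm\delta_{T-i}=0\quad(|T|=n+2),\qquad \sum_{i\notin T}\pm w_i\,\delta_{T+i}=0\quad(|T|=n),\tag{2.2}$$
where $T\pm i$ means adding or removing $i$. The first says that the boundary of a boundary is zero. The second is $\delta_T\wedge w=0$.

Call $I,I'$ *adjacent* if $d(I,I')=1$.

**Lemma 1.** *Let $B'$ be obtained by subtracting $1$ from every entry of $B$. In terms of minors,*
$$\langle\delta_I,\delta_{I'}\rangle=\det B_{II'}-\det B'_{II'}.\tag{2.3}$$
*In particular $\langle\delta_I,\delta_I\rangle=(1-t_I)/\pi_I$. If $|T|=n$ and $i<j$ lie outside $T$, then*
$$\langle\delta_{T+i},\delta_{T+j}\rangle=\frac{\eta}{\pi_T},\qquad \langle\delta_{T+j},\delta_{T+i}\rangle=\frac{t_T}{\eta\,\pi_T},\qquad \eta=\prod_{k\in T,\ i<k<j}(-t_k).\tag{2.4}$$

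*Proof.* Use the basis $e_{i_0},\gamma_{i_0i_1},\dots,\gamma_{i_{n-1}i_n}$ of $K^I$, and similarly for $I'$. The two matrices then differ only by $1$ in the corner entry, whose cofactor is $\langle\delta_I,\delta_{I'}\rangle$. This proves (2.3). For $I=I'$ both minors are triangular.

For $(I,I')=(T+i,T+j)$ both minors are block triangular, with a middle block involving the indices from $i$ to $j$. For $B'$ this block has a zero row. For $B$ it has entries $1$ on and above the diagonal, $1/(1-t_k)$ on the subdiagonal, and $0$ elsewhere. Its determinant is $\prod_k(-t_k)/(1-t_k)$, which gives the first formula of (2.4). The second follows by $\varepsilon$-Hermitian symmetry. ∎

**Lemma 2.** *Let $S\subsetneq[m]$ with $|S|\ge n+1$, and put $Y_S=\bigwedge^nH_S$. There is $Z_S\in\Gamma$ with $(Z_S-1)V\subset Y_S$ that acts on $Y_S$ as the scalar $t_S$.*

*Proof.* Choose a disc $\Delta\subset\mathbb C$ containing the arcs $\gamma_{ij}$ for $i,j\in S$, and no $p_j$ with $j\notin S$. After an isotopy of $\mathbb C$, we may assume that $\Delta$ is the unit disc and that $p_j=\rho q_j$ for $j\notin S$. Here the $q_j\ne0$ are fixed and $\rho$ is as large as we please. For $|s|\le1$ put
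$$\ell_i^s=s\,c_np_i^n+\sum_{k<n}c_kp_i^k\quad(i\in S),\qquad \ell_j^s=\ell_j\quad(j\notin S).$$

If $I\subset S$, the determinant of $(\ell_i^s)_{i\in I}$ is $s$ times a Vandermonde determinant. Otherwise put $a=|I\cap S|\le n$ and expand along the rows $j\notin S$. The leading coefficient in $\rho$ is $\pm\prod_{j\in I\setminus S} q_j^a$ times two Vandermonde determinants. It is nonzero and independent of $s$. So for large $\rho$ these determinants do not vanish on $|s|\le1$. Let $Z_S$ be the monodromy around $|s|=1$.

In the chart $c_n=1$, choose a ball $\mathbb B$ about $0$ that contains $\mathrm{Sym}^n\Delta$. Take it so large that, for all $|s|\le1$, its interior meets every nonempty intersection of affine hyperplanes $\ell_i^s=0$ with $i\in S$. For large $\rho$ the other hyperplanes miss $\mathbb B$.

Outside $\mathbb B$ the arrangement has normal crossings for all $|s|\le1$, including $s=0$, and it is transverse to $\partial\mathbb B$. That part of the family, with its local system, is therefore trivial over the $s$-disc. By excision, $Z_S$ acts trivially on $H_n(U,U\cap\mathbb B;\mathcal L)$. So $(Z_S-1)V$ lies in the image of $H_n(U\cap\mathbb B,\mathcal L)$.

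Both $U\cap\mathbb B$ and $\mathrm{Sym}^n(\Delta\cap\Sigma)$ include into $\mathrm{Sym}^n(\mathbb C\setminus\{p_i\}_{i\in S})$ as homotopy equivalences. Hence this image is $Y_S$.

Finally, cycles in $\mathbb B$ are transported by $c\mapsto sc$. This multiplies the value of each form indexed by $S$ by $s$, while the other factors $\ell_j^{\alpha_j}$ are single valued on $\mathbb B$. So $Z_S=t_S$ on $Y_S$. ∎

Being an isometry, $Z_S$ fixes $Y_S^\perp$ pointwise. We record three consequences.

**(2.5)** For $n=1$ the loop above moves the points $p_i$. So for $2\le|S|<m$ there is $\tau_S\in\mathrm{GL}(H)$, equal to $t_S$ on $H_S$ and to $1$ on $H_S^\perp$, with $\bigwedge^n\tau_S\in\Gamma$ for every $n$.

**(2.6)** If $t_S\ne1$, then $H_S$ is nondegenerate by (2.5). In that case $Z_S=1+(t_S-1)\bigwedge^n\mathrm{pr}_S$, where $\mathrm{pr}_S$ is the orthogonal projection onto $H_S$.

**(2.7)** For $I\in\mathcal I$, the element $R_I:=Z_I$ is
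$$R_I(x)=x-\pi_I\langle x,\delta_I\rangle\delta_I.$$

For $t_I\ne1$, (2.7) follows from (2.6) and Lemma 1. The construction works over $\mathbb C$ for all real non-integral $\alpha_i$ with sum zero. The loop does not depend on $\alpha$, and its monodromy matrix is continuous in $\alpha$. So (2.7) also holds when $t_I=1$.

The loop defining $R_I$ is a meridian of the irreducible hypersurface $\det(\ell_i)_{i\in I}=0$, and $M$ is the complement of these hypersurfaces in an affine space. Hence **the $R_I$ normally generate $\Gamma$**.

## 3. A criterion for arithmeticity

Assume the hypotheses of Theorem A. After replacing $J$ by its complement if necessary and relabelling, we may suppose that $J=\{1,\dots,|J|\}$ and $2\le|J|\le|J^c|$. Put
$$v=\sum_{i\in J}w_ie_i\equiv-\sum_{i\notin J}w_ie_i\pmod{Kw}.$$
Since $t_J=1$, this is a nonzero vector in $H_J\cap H_{J^c}$. By (2.1) it is orthogonal to $H_J+H_{J^c}$. Directly from $B$, we get $\langle v,\gamma_{1b}\rangle=-1$ for $b\notin J$.

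The subspace $v\wedge\bigwedge^{n-1}(v^\perp)$ is totally isotropic of dimension $\binom{m-4}{n-1}\ge2$. So $V$ has Witt index at least $2$. Also $\dim V=\binom{m-2}{n}\ge6$.

For a nonzero isotropic $u\in V$, let $N_u$ be the group of isometries that fix $u$ and act trivially on $u^\perp/Ku$. It is the unipotent radical of the stabilizer of $Ku$. Define a homomorphism $\xi:N_u\to u^\perp/Ku$ by
$$gx=x+\langle x,\xi(g)\rangle u\qquad(x\in u^\perp).$$
Its kernel consists of the transvections $x\mapsto x+c\langle x,u\rangle u$ with $\bar c=-\varepsilon c$. The commutator of two elements with images $\xi,\xi'$ is the transvection with
$$c=\pm(\langle\xi,\xi'\rangle-\langle\xi',\xi\rangle).\tag{3.1}$$

Let $\Xi(u)$ be the $\mathbb Q$-span of $\xi(\Gamma\cap N_u)$. It is stable under every element of $\Gamma$ that fixes $u$. A *root* is a vector $g\delta_I$ with $g\in\Gamma$, and its *reflection* is $gR_Ig^{-1}$.

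**Lemma 3.** *Suppose that $u^\perp$ is spanned by a set of roots which is connected under the relation of non-orthogonality. If $\Xi(u)$ contains the image of $K\delta$ for one root $\delta$ of this set, then $\Gamma$ is arithmetic.*

*Proof.* The reflections in these roots fix $u$. If $\langle\delta,\delta'\rangle\ne0$ and $R'$ is the reflection in $\delta'$, then $(R'-1)K\delta=K\delta'$. Hence $\Xi(u)=u^\perp/Ku$. By (3.1), commutators span $\ker\xi$ over $\mathbb Q$. So $\Gamma$ contains a finite index subgroup of the integral points of $N_u$.

Choose $I$ with $\langle u,\delta_I\rangle\ne0$ and put $u'=R_Iu$. By conjugation the same holds for $N_{u'}$. Since $\langle u',u\rangle\ne0$, the two parabolic subgroups are opposite.

Now apply (U) to $\mathrm{SU}(V)$ over $K\cap\mathbb R$, or to $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$ if $K=\mathbb Q$. This suffices, because the determinant of an integral isometry is a root of unity in $K$. ∎

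**Lemma 4.** *Let $\delta\perp u$ and $\delta'=\lambda\delta+cu$, with $\lambda\bar\lambda=1$ and $c\ne0$. Suppose that $\Gamma$ contains*
$$R:x\mapsto x-\pi\langle x,\delta\rangle\delta,\qquad R':x\mapsto x-\pi\langle x,\delta'\rangle\delta',$$
*with the same $\pi\ne0$. Then $R^{-1}R'\in N_u$ and $\xi(R^{-1}R')=-\bar\pi\lambda\bar c\,\delta$.*

*Proof.* Both maps fix $u$, and $R'x=Rx-\pi\bar\lambda c\langle x,\delta\rangle u$ for $x\in u^\perp$. ∎

## 4. Proof of Theorem A

### 4.1. The isotropic vector

Call $(P,Q)$ *admissible* if $P\subset J$ and $Q\subset J^c$ are intervals with
$$|P|+|Q|=n+1,\qquad 1\le|P|\le|J|-1,\qquad 2\le|Q|\le|J^c|-2.$$
For such a pair put
$$u=\delta_P\wedge v\wedge\delta_Q.$$
The sum $H_P+Kv+H_Q$ is direct: in a relation modulo $w$, look first at a coordinate in $J^c\setminus Q$ and then at one in $J\setminus P$. So $u\neq0$. It is isotropic because $v$ is orthogonal to this sum.

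Let $\mathcal N\subset\mathcal I$ consist of the sets $P'\cup Q'$ with
$$P'\subset J,\quad Q'\subset J^c,\quad |P'|=|P|,\quad d(P,P')\le1,\quad d(Q,Q')\le1.$$
Put $\mathcal O=\mathcal I\setminus\mathcal N$. Admissibility lets us fix $Q_0\subset J^c$ with $|Q_0|=|Q|$ and $d(Q,Q_0)=2$.

**Lemma 5.** *The $\delta_I$ with $I\in\mathcal O$ span $u^\perp$, and $\mathcal O$ is connected under adjacency.*

*Proof. Orthogonality.* Suppose $\langle u,\delta_I\rangle\ne0$. Then $H_P\oplus Kv\oplus H_Q$ and $H_I$ are perfectly paired. Since $H_{I\cap J}$ is orthogonal to $Kv+H_Q$, we get $|I\cap J|\le|P|$. Similarly $|I\cap J^c|\le|Q|$, so both are equalities.

By (2.1), the pairing of $H_P$ with $H_I$ has rank at most $|I\cap P|$. Hence $|I\cap P|\ge|P|-1$, and likewise for $Q$. So $I\in\mathcal N$.

*Spanning.* Let $f$ be a linear form vanishing on all $\delta_I$ with $I\in\mathcal O$, and write $f(P',Q')=f(\delta_{P'\cup Q'})$. Fix $Q'$. Let $i,i'$ denote distinct elements of $P$, and $k,k'$ distinct elements of $J\setminus P$. Apply (2.2) to the following sets $T$, dropping the terms in $\mathcal O$.

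* $T=(P-i-i'+k)\cup Q'$ shows that $f(P-i+k,Q')$ and $f(P-i'+k,Q')$ vanish together.
* $T=(P-i+k+k')\cup Q'$ shows that $f(P-i+k,Q')$ and $f(P-i+k',Q')$ vanish together.
* $T=(P+k)\cup Q'$ expresses $f(P,Q')$ in terms of the $f(P-i+k,Q')$.

So if $f(P_1,Q')=0$ for one $P_1$ with $d(P,P_1)=1$, then $f(P',Q')=0$ for all $P'$. The same holds with $P$ and $Q$ exchanged. Thus $f$ is determined by a single value $f(P_1,Q_1)$ with $d(P,P_1)=d(Q,Q_1)=1$. The span therefore has codimension at most one, and so equals $u^\perp$.

*Connectedness.* Each layer $\{I:|I\cap J|=a\}$ is connected, and consecutive nonempty layers are joined by edges. The set $\mathcal O$ contains every layer except the one with $a=|P|$. Every member of that layer has neighbours in both adjacent layers, and its member $P\cup Q_0$ lies in $\mathcal O$. ∎

**Lemma 6.** *For $I\in\mathcal O$, the $\mathbb Q$-space $\Lambda_I=\{\lambda\in K:\lambda\delta_I\in\Xi(u)\}$ is $0$ or $K$.*

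*Proof.* For adjacent $I,I'\in\mathcal O$ put $c(I,I')=\pi_{I'}\langle\delta_I,\delta_{I'}\rangle$, which is nonzero by (2.4). Applying $R_{I'}-1$ gives $c(I,I')\Lambda_I\subset\Lambda_{I'}$. By symmetry the dimensions agree, so equality holds.

The subfield $F=\{\lambda\in K:\lambda\Lambda_I\subset\Lambda_I\}$ is therefore independent of $I\in\mathcal O$. It contains the product of the $c(I,I')$ around any closed path in $\mathcal O$. It also contains $t_I$ for $I\in\mathcal O$, since $R_I\delta_I=t_I\delta_I$. We show that $F=K$.

Given distinct $b,b',b''\in J^c$, admissibility allows us to choose an $n$-set $T$ avoiding them with $|T\cap J|=|P|+1$. Then $T+b$, $T+b'$, $T+b''$ form a triangle in $\mathcal O$. By (2.4), the products around it in the two directions have ratio $t_T^{\pm1}$. Hence $t_b=t_{T+b}/t_T\in F$ for every $b\in J^c$.

Given $j\in J$, choose $P'\subset J-j$ of size $|P|$, and $b\in Q_0$. Both $P'\cup Q_0$ and $(P'+j)\cup(Q_0-b)$ lie in $\mathcal O$. So $t_j/t_b\in F$, and therefore $t_j\in F$. ∎

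By Lemmas 3–6, it now suffices to find an admissible pair, a set $I\in\mathcal O$ and an element $g\in\Gamma$ with
$$g\delta_I=\lambda\delta_I+cu,\qquad\lambda\bar\lambda=1,\quad c\ne0.\tag{4.1}$$

### 4.2. Construction of $g$

In the first two cases put $b=|J|+1$, $\tau=\tau_{J+b}$ and $g=\bigwedge^n\tau$. By (2.1) and (2.5), $\tau$ is $t_b$ on $H_{J+b}$ and the identity on $H_{J^c-b}$. The vector $\gamma_{b,b+1}-v/w_b$ lies in $H_{J^c-b}$. Hence
$$\tau\gamma_{b,b+1}=\gamma_{b,b+1}+\frac{t_b-1}{w_b}v,\qquad \tau\gamma_{1,b+1}\equiv t_b\gamma_{1,b+1}+(1-t_b)\gamma_{b,b+1}\pmod{Kv}.$$

**Case 1: $|J^c|\ge n+2$.** Take $P=\{1\}$, $Q=\{b+1,\dots,b+n\}$ and $I=Q+b\in\mathcal O$. The pair is admissible because $n\ge2$. Since $\delta_I=\gamma_{b,b+1}\wedge\delta_Q$, we get
$$g\delta_I=\delta_I+\frac{t_b-1}{w_b}u.$$

**Case 2: $|J|\le n$.** Take $P=\{1,\dots,|J|-1\}$, $Q=\{b,\dots,n+2\}$ and $I=J\cup(Q-b)\in\mathcal O$. The pair is admissible because $m\ge n+4$. Here $\delta_I=\delta_J\wedge\gamma_{1,b+1}\wedge\delta_{Q-b}$, and $\delta_J$ is a nonzero multiple of $\delta_P\wedge v$. So
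$$g\delta_I=t_b^{|J|}\delta_I+t_b^{|J|-1}(1-t_b)\,\delta_J\wedge\delta_Q$$
has the form (4.1).

**Case 3: $|J|=|J^c|=n+1$ and $n\ge3$.** Let $a<b<b'<a'$ be the first four elements of $J^c$. Take $P=\{1,\dots,n-1\}$, $Q=\{b,b'\}$ and $I=P\cup\{a,a'\}\in\mathcal O$. Then $\delta_I=\delta_P\wedge\gamma_{1a}\wedge\gamma_{aa'}$.

For $k\in\{b,b'\}$ put
$$\mathrm{pr}_k=\mathrm{pr}_{J+k},\qquad \Pi_k=\textstyle\bigwedge^n\mathrm{pr}_k,\qquad y_k=\delta_P\wedge\gamma_{1k}\wedge v.$$
By (2.6), $Z_k=1+(t_k-1)\Pi_k$ lies in $\Gamma$.

The orthogonal of $H_J$ in $H_{J+k}$ is $Kv$, so $\mathrm{pr}_k(H_{J^c})\subset Kv$. In particular $\mathrm{pr}_k\gamma_{1j}\equiv\gamma_{1k}\pmod{Kv}$ for all $j\in J^c$. Since $\langle\gamma_{aa'},\gamma_{1k}\rangle=-1=\langle v,\gamma_{1k}\rangle$, we also have $\mathrm{pr}_k\gamma_{aa'}=v$. Therefore
$$\Pi_k\delta_I=\Pi_ky_b=\Pi_ky_{b'}=y_k,\qquad y_b-y_{b'}=u,\qquad\Pi_ku=0.$$
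So both $Z_k$ fix $u$, and
$$(Z_bZ_{b'}-Z_{b'}Z_b)\delta_I=(t_b-1)(t_{b'}-1)u.$$
Thus $g=(Z_{b'}Z_b)^{-1}Z_bZ_{b'}$ satisfies (4.1).

These cases cover everything except $(n,m,|J|)=(2,6,3)$.

### 4.3. Triple covers branched along six lines

In the remaining case, all $t_i$ equal a primitive cube root of unity $t$, and every $R_I$ is a transvection. We use two commuting transvections, an idea used for symplectic groups in [BDN].

Put $[x,y]=(1-t)^2\langle x,y\rangle$. Lemma 1 gives the following values.

| $[\,\cdot\,,\cdot\,]$ | $\delta_{124}$ | $\delta_{125}$ | $\delta_{134}$ | $\delta_{135}$ |
|---|---|---|---|---|
| $\delta_{123}$ | $1$ | $1$ | $-t$ | $-t$ |
| $\delta_{145}$ | $-t$ | $t^2$ | $-t$ | $t^2$ |

It also gives $[\delta_{123},\delta_{145}]=[\delta_{134},\delta_{125}]=0$ and $[\delta_{124},\delta_{125}]=[\delta_{124},\delta_{134}]=1$.

The plane $W=K\delta_{123}+K\delta_{145}$ is totally isotropic. Put $u=\delta_{145}+t\delta_{123}$ and $u'=\delta_{145}-\delta_{123}$. Then $u\perp\delta_{124}$ and $u'\perp\delta_{134}$.

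By Lemma 4, $R_{123}^{-1}R_{145}$ lies in $N_u$, and its image $\xi$ is a nonzero multiple of $\delta_{123}$. By (3.1), its commutator with its conjugate under $R_{124}$ is the transvection along $u$ with
$$c=\pm(\pi-\bar\pi)\,|\langle\xi,\delta_{124}\rangle|^2,\qquad\pi=(1-t)^3.$$
This is nonzero because $\pi$ is purely imaginary. Using $R_{134}$ in the same way gives a nontrivial transvection along $u'$.

The isometries fixing $W^\perp$ pointwise form the four-dimensional $\mathbb Q$-space of skew-Hermitian tensors in $W\otimes\overline W$. Since $t\notin\mathbb Q$, the transvections along $\delta_{123},\delta_{145},u,u'$ span it. So for each $\zeta\in W$, the group $\Gamma$ contains a positive power of
$$x\mapsto x+\langle x,\zeta\rangle u-\langle x,u\rangle\zeta.$$
Hence $\Xi(u)$ contains the image of $K\delta_{123}$.

The five roots $\delta_{123},\delta_{145},\delta_{124},\delta_{135}$ and
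$$z=R_{125}R_{134}\delta_{124}=\delta_{124}-(1-t)(\delta_{125}+\delta_{134})$$
are independent. By the table they are orthogonal to $u$, so they span $u^\perp$. They are connected, by the table and because $[\delta_{123},z]=-2$. Lemma 3 completes the proof of Theorem A. ∎

### 4.4. Proof of Corollary B

For part 2, take any $J$ of size $r$. With $r=2$ this gives part 1 for $2\le n\le m-4$.

The case $n=1$ is A'Campo's theorem [A]. For $n=m-3$ we have $V=\bigwedge^{m-3}H\cong H$ as representations of $\mathrm{Sp}(H)$, and $\Gamma$ contains the image of the hyperelliptic monodromy group. So this case also follows from [A]. ∎

## 5. Proof of Theorem C

Let all $t_i=-1$. The form on $L$ is $(\,,)=2^n\langle\,,\rangle$, and
$$R_I(x)=x-2(x,\delta_I)\delta_I.$$
By Lemma 1, $C_{II}=(1+\varepsilon)/2$, and $C_{II'}=\pm1$ for adjacent sets. Moreover
$$C_{II'}\in2^{d(I,I')-1}\mathbb Z.\tag{5.1}$$
Indeed, by (2.3), $2C_{II'}$ is a difference of minors of the integer matrices $2B$ and $2B'$. Each of these minors has $d(I,I')$ rows consisting of even entries.

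### Step 1: $\Gamma\subset\mathfrak A(2)$

Decompose $\Sigma$ into the $m-1$ intervals $(p_i,p_{i+1})$ and an open disc. Stratify $U=\mathrm{Sym}^n\Sigma$ by the number of points in each piece.

For $j\ge2$, the space $\mathrm{Sym}^j\mathbb R$ is a closed half space and has zero Borel–Moore homology. So a stratum contributes only if each interval contains at most one point. If $k$ points lie in the disc, it then contributes only in degree $n+k$.

The integral twisted Borel–Moore homology in degree $n$ is therefore generated by products of $n$ distinct intervals. Its image in $V$ is $L$, so $\Gamma$ preserves $L$. The $R_I$ normally generate $\Gamma$ and lie in $\mathfrak A(2)$, which is normal in the isometry group of $L$. Hence $\Gamma\subset\mathfrak A(2)$.

### Step 2: the 2-adic closure

The closure $\Gamma_2$ of $\Gamma$ in $\mathrm{GL}(L\otimes\mathbb Z_2)$ is a pro-2 group. In a pro-2 group, normal generators are generators. So the $R_I$ generate $\Gamma_2$ topologically.

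By (5.1) and the triangle inequality, the matrices with $a_{II'}\in2^{1+d(I,I')}\mathbb Z_2$ are closed under $(a,b)\mapsto aCb$. They form a pro-2 group under
$$a\circ b=a+b+aCb,$$
with anti-involution $a^*=\varepsilon a^t$. We have $g_{a\circ b}=g_ag_b$, and $g_{a^*}$ is the adjoint of $g_a$.

So $\mathcal G=\{a:a^*\circ a=0\}$ is a closed subgroup. Writing $E_{II'}$ for matrix units, it contains $r_I=-2E_{II}$, and $g_{r_I}=R_I$. We claim that the $r_I$ generate $\mathcal G$ topologically.

For $a\in\mathcal G$ divisible by $2^k$, call $2^{-k}a\bmod2$ its *symbol of level $k$*. Symbols add under $\circ$. They are symmetric matrices supported on the pairs with $d(I,I')\le k-1$. If $n$ is even and $k\ge2$, their diagonal vanishes, because $2a_{II}\equiv0\pmod{2^{2k}}$. It suffices to realize all matrices with these properties as symbols of elements of the group generated by the $r_I$.

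*Diagonal symbols.* The element $r_I$ has symbol $E_{II}$ at level $1$. For odd $n$, its power $-2^kE_{II}$ has that symbol at level $k$.

*Off-diagonal symbols.* The commutator of elements $a,b$ of levels $k,l$ is congruent to $aCb-bCa$ modulo $2^{k+l+1}$. For adjacent $I,I'$, the commutator of $r_I$ and $r_{I'}$ therefore has symbol $E_{II'}+E_{I'I}$ at level $2$.

Now let $d=d(I,I')\ge2$. Choose $I''$ adjacent to $I$ with $d(I'',I')=d-1$. By induction, some element has symbol $E_{I''I'}+E_{I'I''}$ at level $d$. Since $C_{II''}$ is odd and $C_{II'}$ is even, its commutator with $r_I$ has symbol $E_{II'}+E_{I'I}$ at level $d+1$.

Finally, squaring an element of level $k\ge2$ gives the same symbol at level $k+1$. This proves the claim, and so
$$\Gamma_2=\{g_a:a\in\mathcal G\}.\tag{5.2}$$

### Step 3: the odd primes

Let $G$ be $\mathrm{Sp}(L)$ or $\mathrm{Spin}(L)$. Let $\tilde\Gamma$ be the full preimage of $\Gamma$ in $G(\mathbb Z)$, and let $\hat\Gamma$ be its closure in $\prod_pG(\mathbb Z_p)$. We show that $\hat\Gamma$ contains the factor $G(\mathbb Z_p)$ for each odd $p$. This refines [XX], where the primes are treated one at a time.

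Use Case 2 of §4.2 with $J=\{1,2\}$. Then $u=-2u_0$, where $u_0=\gamma_{12}\wedge\delta_Q$ is primitive in $L$. The constants in (4.1) and Lemma 4, the $w_i$, and the $c(I,I')$ are all of the form $\pm2^k$. So $\xi(\Gamma\cap N_u)$ contains a power of $2$ times $\delta_I$ for every $I\in\mathcal O$.

The spanning argument of Lemma 5 works modulo every odd prime. So these $\delta_I$ generate a subgroup of 2-power index in $L\cap u^\perp$. The lattice $(L\cap u^\perp)/\mathbb Zu_0$ is unimodular. Together with (3.1), this shows that $\Gamma\cap N_u$ has 2-power index in $N_u(\mathbb Z)$. Unipotent groups lift canonically to $G$, so $\hat\Gamma$ contains the factor $N_u(\mathbb Z_p)$.

Choose $I$ with $p\nmid(u_0,\delta_I)$ and put $u'=R_Iu_0$. Then $\hat\Gamma$ also contains $N_{u'}(\mathbb Z_p)$, and $(u',u_0)$ is a $p$-adic unit. The reductions of these two groups are opposite unipotent radicals. Since $G$ is simply connected, they generate $G(\mathbb F_p)$.

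Each further congruence quotient of $G(\mathbb Z_p)$ is the Lie algebra over $\mathbb F_p$. For odd $p$ this is an irreducible $G(\mathbb F_p)$-module, and $N_u(\mathbb Z_p)$ contributes a nonzero element to each quotient. Hence $\hat\Gamma\supset G(\mathbb Z_p)$.

### Step 4: conclusion

*Part 1.* By Step 3, $\hat\Gamma=\tilde\Gamma_2\times\prod_{p\ne2}G(\mathbb Z_p)$, where $\tilde\Gamma_2$ is the 2-adic closure of $\tilde\Gamma$. Theorem A and (CSP) now give
$$\tilde\Gamma=G(\mathbb Z)\cap\tilde\Gamma_2.$$
For odd $n$ this is the assertion, by (5.2).

For even $n$, let $g\in\mathfrak A\cap\Gamma_2$. After multiplying by some $R_I$, we may assume that $\det g=1$. Since its spinor norm is trivial, $g$ lifts to $G(\mathbb Z)$. The group $\tilde\Gamma_2$ maps onto $\Gamma_2\cap\mathrm{SO}$ and contains the kernel of $\mathrm{Spin}\to\mathrm{SO}$. So it contains this lift, and $g\in\Gamma$. The reverse inclusion follows from Steps 1 and 2.

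*Part 2.* The $\delta_I$ with $1\in I$ and $m\notin I$ form a $\mathbb Z$-basis of $L$, and their index sets are at mutual distance at most $D$. By unimodularity, each $g\in\mathfrak A(2^{D+1})$ equals $g_a$ for a unique matrix $a$ supported on these indices, and $2^{D+1}$ divides $a$. As $g$ is an isometry, the same uniqueness gives $a^*\circ a=0$. So $a\in\mathcal G$ and $g\in\Gamma$.

*Part 3.* Choose a symplectic basis $(A_i,B_i)$ of $H_{\mathbb Z}$; it has at least $n$ pairs. Let $\iota$ be contraction with the $A_1$-coordinate $\varphi$. Identify $x\otimes y$ with the endomorphism $(\cdot,y)x$, and define
$$\Phi:L\otimes L\to\textstyle\bigwedge^{2n-2}H_{\mathbb Z},\qquad\Phi(x\otimes y)=\iota x\wedge\iota y.$$

If $d(I,I')\le n-2$, then $H_{I\cap I'}$ has dimension at least two, so it contains a nonzero vector of $\ker\varphi$. This vector divides both $\iota\delta_I$ and $\iota\delta_{I'}$, so $\Phi(\delta_I\otimes\delta_{I'})=0$. By part 1, it follows that $\Phi(g-1)\equiv0\pmod{2^n}$ for all $g\in\Gamma$.

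Put $x=A_1\wedge\dots\wedge A_n$ and $y=A_1\wedge B_2\wedge\dots\wedge B_n$. They span a totally isotropic plane, so
$$h=1+2^{n-2}(x\otimes y-\varepsilon\,y\otimes x)$$
is a unipotent element of $\mathfrak A(2^{n-2})$. But $\Phi(h-1)=2^{n-1}\iota x\wedge\iota y$ is not divisible by $2^n$. So $h\notin\Gamma$.

Finally, for $(n,m)=(3,8)$ we have $D=3$ and $\mathfrak A(2)/\mathfrak A(4)\cong\mathbb F_2^{210}$. By Step 2, the image of $\Gamma$ in this quotient is generated by $\binom84=70$ elements. Hence $[\mathfrak A(2):\Gamma]\ge2^{140}$. ∎
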